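\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\MA}{\mathcal{M}}
\newcommand{\tear}{\mathcal{T}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\inter}{\mathrm{int}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The size of free discontinuities in optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J96, 49Q22}

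\begin{abstract}
We estimate the volume near the set where the subdifferential of a convex function meets a given hypersurface. The hypersurface may be curved, and need not lie in a gap between the gradients. As an application, we show that if the target of a quadratic optimal transport problem has piecewise $C^{d,\alpha}$ boundary and $s=d+\alpha\ge1$, then the $r$-neighborhood of the closed singular set locally has volume $O(r^{s/(s+1)})$. For smooth targets this set therefore has Minkowski dimension at most $n-1$. The exponent $s/(s+1)$ is optimal for every $s$. We also show that the conjectured bound $n-1$ on the Hausdorff dimension, recently proved for $C^\infty$ domains, fails for targets of every finite order of smoothness, already in the plane.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A basic problem in the regularity theory of optimal transport is to decide how large the singular set of an optimal map can be. For the quadratic cost on $\R^n$ the map is the gradient of a convex function \cite{Br}. Caffarelli \cite{Ca} proved it regular when the target is convex and the densities are bounded away from zero and infinity. For other targets the map may tear the source. Its discontinuities lie on countably many hypersurfaces by a theorem of Zaj\'i\v cek \cite{Za}, and in the plane they were described in detail by Yu \cite{Yu} and Figalli \cite{Fi10}. To obtain an open set on which the map is regular, however, one must remove their closure. Figalli and Kim \cite{FK} showed that this closure has zero volume, and De Philippis and Figalli \cite{DF15} did the same for general costs. The problem of finding a better bound was raised in \cite{DF14}, and Kitagawa and McCann \cite{KM} record the conjecture that the dimension is at most $n-1$.

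Kitagawa and McCann supported the conjecture by studying targets whose pieces are separated by hyperplanes. Their explicit function theorem says that two convex functions whose subdifferentials lie on opposite sides of a slab coincide along the Lipschitz graph of a difference of convex functions. Chen and Liu \cite{CL} proved higher regularity of this graph when the two pieces are convex. Polygonal and polyhedral targets were treated in \cite{CLL,CLLLWa}, and McCann and Rakshit \cite{McR} bounded the length of the singular set for polygons. The strongest general result we know is due to Chen, Li, Li, Liu and Wu \cite{CLLLWb}: if both domains and both densities are $C^\infty$, the singular set has Hausdorff dimension at most $n-1$.

Our core result, Theorem \ref{thm: core}, removes both the flatness and the gap from the separation hypothesis of \cite{KM}. The slab is replaced by a $C^{d,\alpha}$ hypersurface, and the gradient is only asked not to concentrate near it. With $s=d+\alpha\ge 1$, we show that the points whose subdifferential meets the hypersurface have an $r$-neighborhood of volume at most $Cr^{s/(s+1)}$. We do not recover the graph representation of \cite{KM}, and the examples below show that no such representation holds in this generality.

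The application concerns probability densities $f$ and $g$ on bounded open sets $\Omega,\Omega^*\subset\R^n$, and the map $T$ which solves
\begin{equation}\label{OT}\tag{OT}
\min\Big\{\int_\Omega|x-T(x)|^2f(x)\,dx\ \Big|\ T_\#(f\,dx)=g\,dy\Big\}.
\end{equation}
Suppose that $f$ and $g$ are bounded away from zero and infinity, and that $\partial\Omega^*$ is piecewise $C^{d,\alpha}$. Theorem \ref{thm: OT} shows that the closed singular set $\Sigma$ satisfies
\begin{equation}\label{eq: intro}
|\Nb_r(\Sigma\cap K)|\le Cr^{s/(s+1)}\qquad(0<r\le1)
\end{equation}
for each compact $K\subset\Omega$. The estimate holds up to the boundary if $\Omega$ is Lipschitz, and $C$ depends on the densities only through their bounds. Thus $\Sigma$ locally has upper Minkowski dimension at most $n-1+\frac1{s+1}$. For smooth targets this strengthens the theorem of \cite{CLLLWb} from Hausdorff to Minkowski dimension. For targets of finite smoothness, such as Lipschitz domains, we know of no earlier general bound below $n$.

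The term $\frac1{s+1}$ is really present. Theorem \ref{thm: examples} shows that the exponent in \eqref{eq: intro} cannot be improved for any $s$. It also gives, for every $s$, a planar $C^{d,\alpha}$ target for which the closure of the discontinuities has \emph{Hausdorff} dimension as close as we like to $1+\frac1{4s}$ or larger. In these examples the source is a disc with constant density, and $g$ is smooth in $\Omega^*$ and bounded away from zero and infinity. So the conjecture is false for targets of class $C^k$, however large $k$ is, and the $C^\infty$ hypothesis on the target in \cite{CLLLWb} is needed. In particular the planar case, credited in \cite{KM} to \cite{Fi10}, needs such a hypothesis once the discontinuity set is replaced by its closure.

Some questions remain open. We do not determine the largest Hausdorff dimension for a given $s$; we only place it between $n-1+\frac1{4s}$ and $n-1+\frac1{s+1}$. In our examples $g$ is not asserted to be continuous up to the boundary, and its bounds deteriorate as the extremal exponents are approached. The conjecture of Mooney and Rakshit \cite{MR} that the singular set has finite length for smooth planar domains is not settled here, although our first example has infinite length with a target of any prescribed finite smoothness.

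The proof of the upper bound owes several ideas to \cite{CLLLWb}. These are the Taylor expansion of the boundary in a normalized section, the alternative between a costly section and a nearly one dimensional one, and the contraction of a covering sum weighted by a small power. Comparing coverings with the Laplacian goes back at least to Mooney \cite{Mo}. We run the induction over all Euclidean balls of a given radius, without exceptional sets or blow-up limits, and this is what yields a Minkowski estimate with the exact exponent. The costly balls are counted by combining the divergence structure of the Hessian minors \cite{Re} with a logarithmic Laplace transform, as in the entropic barrier of Bubeck and Eldan \cite{BE}. The examples use anisotropic potentials in the spirit of Wang \cite{Wa}, and a penalized equation modelled on Savin's obstacle problem \cite{Sa}.

Section \ref{sec: core} states and proves the volume estimate for convex functions. Section \ref{sec: OT} applies it to optimal transport. Section \ref{sec: examples} constructs the examples, and does not rely on the upper bound.

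Throughout, $n\ge2$, and
\[
s=d+\alpha\ge1,\qquad d\in\Z_{\ge0},\qquad 0<\alpha\le1,\qquad \sigma:=\frac s{s+1}.
\]
Thus $s=1$ refers to Lipschitz regularity and $s=2$ to $C^{1,1}$. We write $|E|$, $E^{\cl}$ and $E^{\inter}$ for the Lebesgue measure, closure and interior of a set, and $\Nb_r(E)=\{x\mid\dist(x,E)<r\}$. Open and closed balls are $B_r(x)$ and $\bar B_r(x)$, centered at the origin if $x$ is omitted. The subdifferential of a convex function $u$ is $\partial u$, its Legendre transform is $u^*$, and its Monge--Amp\`ere measure is $\MA u(E)=|\partial u(E)|$. Absolutely continuous measures are identified with their densities.

\section{A volume estimate for tears without a separating hyperplane}\label{sec: core}

In this section $c$ and $C$ are positive constants depending only on $n$ and $s$, unless further dependence is shown.

\begin{defin}[Normalized defining functions]
For a $C^{d}$ function $P$ on a Euclidean space, let $[P]_s$ be the largest of the numbers $\sup|D^jP|$, $1\le j\le d$, and the $\alpha$-H\"older seminorm of $D^dP$. We call $P$ \emph{normalized} if $[P]_s\le1$. A normalized function is $1$-Lipschitz.
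\end{defin}

\begin{thm}[Volume near the preimage of a hypersurface]\label{thm: core}
Let $u:B_4\to\R$ be convex and $1$-Lipschitz, and let $P:\R^n\to\R$ be normalized. Let $Z\subset B_1$ be any set such that $\partial u(x)$ contains a zero of $P$ for each $x\in Z$. Suppose that for some $M\ge1$,
\begin{equation}\label{eq: hyp}
\big|\{x\in\Nb_r(Z)\mid |P(Du(x))|\le r^\sigma\}\big|\le Mr^\sigma\qquad(0<r\le1).
\end{equation}
Then $|\Nb_r(Z)|\le CMr^\sigma$ for all $0<r\le1$.
\end{thm}

The set in \eqref{eq: hyp} is part of $\Nb_r(Z)$, so the hypothesis is also necessary for the conclusion. Before giving the proof, we restate the theorem for coincidence sets.

\begin{cor}[Coincidence sets without a gap]
Let $u_\pm$ be convex and $1$-Lipschitz on $B_4$, let $P$ be normalized, and suppose $\partial u_\pm(B_4)\subset\{\pm P\ge0\}$. If $u=\max\{u_+,u_-\}$ satisfies $|\{|P(Du)|\le\delta\}|\le M\delta$ for some $M\ge1$ and all $\delta>0$, then
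\[
\big|\Nb_r(\{u_+=u_-\}\cap B_1)\big|\le CMr^\sigma\qquad(0<r\le1).
\]
\end{cor}

\begin{proof}
Where $u_+=u_-$, the convex set $\partial u$ contains both $\partial u_+$ and $\partial u_-$, and hence a zero of $P$.
\end{proof}

The setting of \cite{KM} is the case in which $P$ is affine and the gradients avoid a slab $\{|P|<\delta_0\}$ altogether.

We need three lemmas. Let $u$ be as in the theorem. For $x\in B_4$ and $h\ge0$, consider the compact convex set
\[
\partial_hu(x):=\{y\mid u(z)\ge u(x)+y\cdot(z-x)-h\ \text{ for all }z\in B_4\}.
\]
It is a section of $u^*$. For $x\in B_1$ and $0<r\le1$, put
\[
\ell(x,r):=\diam\partial u(\bar B_r(x)),\qquad K(x,r):=\partial_{r\ell(x,r)}u(x).
\]

\begin{lem}[Nested sections]\label{lem: nested}
Write $\ell=\ell(x,r)$ and $K=K(x,r)$, and let $y_0\in\partial u(x)$.
\begin{enumerate}[(a)]
\item $\partial u(\bar B_r(x))\subset K\subset\bar B_{2\ell}(y_0)$.
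\item If $x'\in B_1$, $|x'-x|\le r/4$ and $0<r'\le r/4$, then $K(x',r')\subset K$.
\item $\ell\le Cr^{1-n}\Delta u(\bar B_{2r}(x))$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $u(x')\ge u(x)+y_0\cdot(x'-x)$, the definition gives
\begin{equation}\label{eq: transfer}
y\in\partial_{h'}u(x')\ \Longrightarrow\ y\in\partial_hu(x)\quad\text{with }h=h'+|y-y_0|\,|x'-x|.
\end{equation}
Taking $h'=0$ proves the first inclusion in (a). If $y\in K$, $|e|=1$ and $y_e\in\partial u(x+re)$, then
\[
r\,y\cdot e-r\ell\le u(x+re)-u(x)\le r\,y_e\cdot e.
\]
Thus $(y-y_0)\cdot e\le2\ell$, which is the second inclusion.

In (b) we have $\ell(x',r')\le\ell$, so (a) gives $|y-y_0|\le3\ell$ for $y\in K(x',r')$. Now apply \eqref{eq: transfer} with $h'\le r\ell/4$.

For (c), subtract an affine function so that $u\ge0=u(x)$. The mean $m(t)$ of $u$ over $\partial B_t(x)$ is convex and nondecreasing, with $m(0)=0$. Hence
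\[
m(2r)\le 2r\,m'(2r+)=Cr^{2-n}\Delta u(\bar B_{2r}(x)).
\]
The mean value inequality gives $u\le Cm(2r)$ on $\bar B_{3r/2}(x)$. Subgradients on $\bar B_r(x)$ are therefore bounded by $Cm(2r)/r$.
\end{proof}

\begin{lem}[A smoothing adapted to the sections]\label{lem: smoothing}
For each $0<t\le2$ there is a smooth convex function $w$ on $B_4$, with $|Dw|\le C$ on $B_3$, which has the following property. Suppose $x\in B_3$, $t\le h\le2t$ and
\begin{equation}\label{eq: John}
\bar y+A\bar B_1\subset\partial_hu(x)\subset\bar y+nA\bar B_1
\end{equation}
for a positive definite symmetric matrix $A$. Then the ellipsoid
\[
S=\{x'\mid|A(x'-x)|<t/(16n)\}
\]
lies in $B_{1/2}(x)$, and on $S$ we have
\begin{equation}\label{eq: adapted}
|A^{-1}(Dw-\bar y)|\le C,\qquad cA^2\le tD^2w\le CA^2.
\end{equation}
\end{lem}

\begin{proof}
Let $v(y)=\sup_{z\in B_4}(z\cdot y-u(z))$. Since $v(y)-4|y|$ is bounded below,
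\[
w(x'):=t\log\int_{\R^n}e^{(x'\cdot y-v(y))/t}\,dy
\]
is smooth on $B_4$. Its gradient is the mean, and $tD^2w$ is the covariance, of the probability measure with density proportional to the integrand.

Fix $y_0\in\partial u(x)$. The set $\partial_hu(x)$ contains $\bar B_{h/8}(y_0)$. So the eigenvalues of $A$ are at least $t/(8n)$, and $S\subset B_{1/2}(x)$.

The convex function $\phi(y)=u(x)+v(y)-x\cdot y$ is nonnegative and vanishes at $y_0$, and $\partial_hu(x)=\{\phi\le h\}$. In the variable $Y=A^{-1}(y-y_0)$, this sublevel set contains a unit ball and lies in $\bar B_{2n}$. By convexity, $\phi/t\ge|Y|/(2n)-1$ everywhere. For $x'\in S$ put $X=A(x'-x)/t$. The density above is proportional to $e^{X\cdot Y-\phi/t}$. This function is at most $e^{1-|Y|/(4n)}$ everywhere, and at least $e^{-3}$ on a unit ball. Hence $Y$ has bounded mean, and its covariance lies between $cI$ and $CI$. This is \eqref{eq: adapted}.

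Finally, $\partial_tu(x)\subset\bar B_3$ for $x\in B_3$, and John's theorem provides $\bar y$ and $A$ for this set. So \eqref{eq: adapted} bounds $Dw(x)$.
\end{proof}

For a symmetric matrix $H\ge0$ and a vector $\xi$, define
\[
T(H,\xi):=(\tr H)\,\xi\cdot H\xi-|H\xi|^2=\sum_{i=1}^n\big[(e_i\cdot He_i)(\xi\cdot H\xi)-(e_i\cdot H\xi)^2\big].
\]
Each summand is the determinant of a nonnegative $2\times2$ matrix which increases with $H$. Thus $T$ is nonnegative, nondecreasing in $H$, and homogeneous of degree two in $H$.

\begin{lem}[Hessian minors near a level set]\label{lem: minors}
Let $w$ be smooth and convex on $B_3$ with $|Dw|\le L$. Let $G$ be smooth on $\R^n$, with $|DG|\le1$ and $|D^2G|\le m$ for some $m\ge1$. Then for all $\delta>0$,
\[
\int_{B_2\cap\{|G(Dw)|\le\delta\}}T\big(D^2w,DG(Dw)\big)\,dx\le C(L)\,m\delta.
\]
\end{lem}

\begin{proof}
Put $H=D^2w$ and $N=(\tr H)I-H$. The rows of $N$ are divergence free, and $0\le N\le(\Delta w)I$. The matrix $NH$ is symmetric and nonnegative, and $T(H,\xi)=\xi\cdot NH\xi$. Fix a cutoff $\zeta\ge0$, compactly supported in $B_3$ and equal to $1$ on $B_2$. Since $\int_{B_3}\Delta w\le CL$, every smooth $\Psi$ satisfies
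\[
\int\zeta\tr\big(NH\,D^2\Psi(Dw)\big)=-\int D\zeta\cdot N\,D\Psi(Dw)\le CL\sup_{\bar B_L}|D\Psi|.
\]
The choice $\Psi=|y|^2/2$ gives $\int\zeta\tr(NH)\le CL^2$. Next take $\Psi=\Phi\circ G$, where $\Phi$ is smooth and convex, $\Phi''\ge1$ on $[-\delta,\delta]$, and $|\Phi'|\le2\delta$. Then $D^2\Psi=\Phi''DG\otimes DG+\Phi'D^2G$. The first term controls the integral to be estimated, and the second contributes at most $CL^2m\delta$ in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: core}]
We use two small parameters. The first, $\tau\le1/4$, is fixed in Step 5, and the second, $\eta$, is small in terms of $\tau$, $n$ and $s$. Constants $c,C$ do not depend on them unless we say so. For $x\in Z$ set
\[
\gamma(x,r):=\max_{K(x,r)}|P|.
\]
Lemma \ref{lem: nested}(a) gives $\gamma\le2\ell\le4$. Let $r_k=\tau^k$, and let $Z_k$ be a maximal subset of $Z$ whose points are at least $r_k/4$ apart. Put
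\[
\theta:=\frac1{2s},\qquad\kappa:=\sigma(1+\theta)=\frac{2s+1}{2s+2}<1,\qquad W_k:=r_k^n\sum_{x\in Z_k}\gamma(x,r_k)^\theta.
\]
Our aim is to show that $W_k\le CMr_k^\kappa$.

\medskip\noindent\emph{Step 1: four types of points.}
Fix $k$ and write $r=r_k$. We drop the arguments $(x,r)$ from $\ell$, $K$ and $\gamma$. A point $x\in Z_k$ is of \emph{type I} if $\gamma\le r^\sigma$. It is of \emph{type II} if $\gamma>r^\sigma$ and $\ell^s\ge\eta^2\gamma$. When $s=1$ there are no other points, because $\gamma\le2\ell$.

For any other point we have $d\ge1$, $\ell>0$ and
\begin{equation}\label{eq: flat}
\gamma>r^\sigma,\qquad\ell^s<\eta^2\gamma.
\end{equation}
By John's theorem choose $\bar y$ and $A$ satisfying \eqref{eq: John} for $K$. When discussing this point we use orthonormal coordinates in which $A=\diag(a_1,\dots,a_n)$ with $a_1\ge\dots\ge a_n$, and we write $y=\bar y+AY$. By Lemma \ref{lem: nested}(a),
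\[
\ell/(2n)\le a_1\le2\ell.
\]
Let $Q(Y)$ be the Taylor polynomial of $P$ of degree $d$ at a zero $y_0\in\partial u(x)$ of $P$, expressed in the variable $Y$. For $|Y|\le C$, Taylor's theorem and \eqref{eq: flat} give
\begin{equation}\label{eq: Taylor}
|P(y)-Q(Y)|+|A\,DP(y)-DQ(Y)|\le C\ell^s\le C\eta^2\gamma.
\end{equation}
In the variable $Y$, the set $K$ lies between $\bar B_1$ and $\bar B_n$ and contains a zero of $Q$. All norms on polynomials of degree at most $d$ are equivalent. So for small $\eta$, any fixed norm of $Q$ or of $DQ$ is comparable to $\gamma$.

Write $D'=(\partial_2,\dots,\partial_n)$. We call $x$ of \emph{type IV} if
\begin{equation}\label{eq: IV}
a_2\le\eta a_1\quad\text{and}\quad\max_{\bar B_1}|D'Q|\le\eta\gamma,
\end{equation}
and of \emph{type III} otherwise.

\medskip\noindent\emph{Step 2: types I and II.}
The balls $B_{r/8}(x)$, $x\in Z_k$, are disjoint. For $x$ of type I we have $|P(Du)|\le r^\sigma$ almost everywhere on this ball. So \eqref{eq: hyp} gives
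\begin{equation}\label{eq: I}
r^n\,\#\{\text{points of type I}\}\le CMr^\sigma,
\end{equation}
and these points contribute at most $CMr^\kappa$ to $W_k$.

The balls $\bar B_{2r}(x)$ have bounded overlap, and $\Delta u(B_3)\le C$. Hence $r^n\sum_{Z_k}\ell\le Cr$ by Lemma \ref{lem: nested}(c). For type II,
\[
\gamma^\theta=\gamma^{\theta-1/s}\gamma^{1/s}\le r^{\sigma(\theta-1/s)}\eta^{-2/s}\ell.
\]
Since $1-\sigma/s=\sigma$, these points contribute at most $C\eta^{-2/s}r^\kappa$.

\medskip\noindent\emph{Step 3: type III.}
Here $s>1$ and $r^\sigma<\gamma\le2\ell\le4$. Put $\beta=\min\{s-1,1\}$, and let $G$ be a standard mollification of $P$ at scale $r^{\sigma(s-1)/\beta}\le r^\sigma$. Since $DP$ is $\beta$-H\"older,
\begin{equation}\label{eq: G}
\begin{gathered}
|G-P|\le r^\sigma,\qquad|DG|\le1,\qquad|DG-DP|\le Cr^{\sigma(s-1)},\\
|D^2G|\le Cr^{-\sigma\max\{2-s,0\}}\le Cr^{\sigma-1}.
\end{gathered}
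\end{equation}
The last inequality uses $s(2-s)\le1$.

Sort the points of type III into at most $C\log^2(2/r)$ groups, according to the powers of two $t$ and $\delta$ for which $t\le r\ell<2t$ and $\delta\le\gamma<2\delta$. Fix one group, and let $w$ be given by Lemma \ref{lem: smoothing} for this $t$. Each point $x$ of the group has an ellipsoid $S_x\subset B_2$. We claim that
\begin{equation}\label{eq: cost}
|G(Dw)|\le C\delta\ \text{ on }S_x,\qquad
\int_{S_x}T\big(D^2w,DG(Dw)\big)\ge c\,\frac{\eta^2\delta^2}{r^2}\,|S_x|.
\end{equation}

On $S_x$ let $Y=A^{-1}(Dw-\bar y)$ and $\xi=DG(Dw)$. By \eqref{eq: adapted} we have $|Y|\le C$. So \eqref{eq: Taylor} and \eqref{eq: G} give the first assertion. As $r^\sigma\le2\ell$, they also give
\[
|A\xi-DQ(Y)|\le C\eta^2\gamma.
\]
The monotonicity of $T$, together with $a_1/t\ge c/r$, shows that
\[
T(D^2w,\xi)\ge\frac c{t^2}\sum_{i=1}^n(a_i\xi_i)^2\sum_{j\ne i}a_j^2
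\ge\frac c{r^2}\Big[\frac{a_2^2}{a_1^2}(a_1\xi_1)^2+\sum_{i\ge2}(a_i\xi_i)^2\Big].
\]
Regard $Y$ as a function of $X=A(x'-x)/t\in B_{1/(16n)}$. By \eqref{eq: adapted} its derivative is symmetric and lies between $cI$ and $CI$. So this map is injective, its Jacobian is bounded, and its image contains a ball of radius $c$ inside $B_C$.

On such a ball the mean of $|DQ|^2$ is at least $c\gamma^2$, and the mean of $|D'Q|^2$ is at least $c\max_{\bar B_1}|D'Q|^2$. If $a_2>\eta a_1$, the bracket above is at least $\eta^2|A\xi|^2$, and we use the first fact. Otherwise $\max_{\bar B_1}|D'Q|>\eta\gamma$, and we use the second. In both cases the error $C\eta^2\gamma$ is negligible for small $\eta$. This proves \eqref{eq: cost}.

Select a maximal subfamily of the $S_x$ which is pairwise disjoint. If $S_{x'}$ meets $S_x$, then \eqref{eq: adapted} at a common point shows that their matrices $A^2$ are comparable. Hence $S_{x'}\subset x+C(S_x-x)$. Each $S_{x'}$ contains $B_{r/(64n)}(x')$, and these balls are disjoint. By \eqref{eq: cost} and Lemma \ref{lem: minors},
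\[
r^n\,\#\{\text{points of the group}\}\le C\sum_{\text{selected}}|S_x|
\le C\,\frac{r^2}{\eta^2\delta^2}\,r^{\sigma-1}\delta\le C\eta^{-2}r,
\]
because $\delta\ge r^\sigma/2$. So type III contributes at most $C\eta^{-2}r\log^2(2/r)\le C\eta^{-2}r^\kappa$ to $W_k$.

\medskip\noindent\emph{Step 4: type IV.}
Assign to each $x'\in Z_{k+1}$ a \emph{parent} $x\in Z_k$ with $|x'-x|\le r/4$, and call $x'$ a \emph{child} of $x$. Write $\ell'$, $K'$ and $\gamma'$ for the quantities at $(x',\tau r)$. A parent has at most $C\tau^{-n}$ children. By Lemma \ref{lem: nested}(b), $K'\subset K$, so $\gamma'\le\gamma$. We claim that a parent of type IV satisfies
\begin{equation}\label{eq: contraction}
\sum_{\text{children}}(\gamma')^\theta\le C\tau^{1-n}\gamma^\theta.
\end{equation}

Let $p(Y_1)=Q(Y_1,0,\dots,0)$. By \eqref{eq: Taylor} and \eqref{eq: IV},
\begin{equation}\label{eq: onevar}
|P(y)-p(Y_1)|\le C\eta\gamma\quad\text{on }K.
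\end{equation}
On $[-n,n]$ we therefore have $\max|p|\ge\gamma/2$ and $|p'|\le C\gamma$. The subset of $[-n,n]$ where $|p|\le C\eta\gamma$ has at most $2d+1$ components. By Lagrange interpolation, each has length at most $C\eta^{1/d}$. Put $\rho=\tau^{2s}$. If $\eta$ is small, there are thus numbers $c_1,\dots,c_{2d+1}$ such that every zero of $P$ in $K$ satisfies $|Y_1-c_j|\le\rho/20$ for some $j$. We also require $\eta\le\tau\rho/(40n)$.

For each child $x'$ choose a zero $y'\in\partial u(x')$ of $P$. Since $K'\subset K\cap\bar B_{2\ell'}(y')$, estimate \eqref{eq: onevar} gives
\[
\gamma'\le C(\ell'/\ell+\eta)\gamma.
\]
A child with $\ell'\le\rho\ell$ therefore has $(\gamma')^\theta\le C\tau\gamma^\theta$, and the sum over such children obeys \eqref{eq: contraction}. It remains to show that at most $C\tau^{1-n}$ children have $\ell'>\rho\ell$.

For such a child, choose $x''\in\bar B_{\tau r}(x')$ and $y''\in\partial u(x'')$ with $|y''-y'|\ge\ell'/2\ge\rho a_1/4$. Any two points of $K$ differ by at most $2n\eta a_1$ in the directions orthogonal to $e_1$. Hence $|Y_1''-Y_1'|\ge\rho/5$. Divide these children into $2(2d+1)$ classes, according to an index $j$ with $|Y_1'-c_j|\le\rho/20$ and the sign of $Y_1''-Y_1'$.

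Let $x'$ and $\tilde x'$ lie in one class, say with positive sign. Then $\tilde Y_1''-Y_1'\ge\rho/10$, and the monotonicity of $\partial u$ gives
\[
0\le(\tilde x''-x')\cdot(\tilde y''-y')\le(\tilde x_1''-x_1')\,a_1(\tilde Y_1''-Y_1')+2n\eta a_1r.
\]
It follows that $\tilde x_1''-x_1'\ge-20n\eta r/\rho\ge-\tau r$, and so $\tilde x_1'-x_1'\ge-2\tau r$. Exchanging the two children shows that $|\tilde x_1'-x_1'|\le2\tau r$. The negative sign is treated in the same way. Each class thus lies in a slab of thickness $2\tau r$ within $\bar B_{r/4}(x)$, and has at most $C\tau^{1-n}$ members. This proves \eqref{eq: contraction}.

\medskip\noindent\emph{Step 5: conclusion.}
The children of any parent contribute at most $Cr^n\gamma^\theta$ to $W_{k+1}$. We use this for types I--III, and \eqref{eq: contraction} for type IV. Steps 2 and 3 then give
\[
W_{k+1}\le C_0\tau W_k+C(\eta)Mr_k^\kappa,
\]
where $C_0$ depends only on $n$ and $s$. Since $\kappa<1$, we can fix $\tau$ with $C_0\tau\le\tau^\kappa/2$, and then fix $\eta$. As $W_0\le C$, induction yields $W_k\le CMr_k^\kappa$.

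Points not of type I have $\gamma>r_k^\sigma$. Together with \eqref{eq: I}, this gives
\[
r_k^n\,\#Z_k\le CMr_k^\sigma+r_k^{-\sigma\theta}W_k\le CMr_k^\sigma.
\]
For $r_{k+1}<r\le r_k$ the balls $B_{2r_k}(x)$, $x\in Z_k$, cover $\Nb_r(Z)$. The theorem follows.
\end{proof}

\section{Applications to optimal transport}\label{sec: OT}

Let $f$ and $g$ be probability densities on bounded open sets $\Omega,\Omega^*\subset\R^n$. By Brenier's theorem \cite{Br}, \eqref{OT} is solved by the almost everywhere unique map $Du$ which pushes $f$ forward to $g$ and has $u$ convex. We may take $u$ to be a supremum of affine functions with slopes in $(\Omega^*)^{\cl}$, so that it is Lipschitz on $\R^n$.

\begin{defin}[Tear and singular set]
The \emph{tear} $\tear$ is the set of points of $\Omega$ at which $u$ is not differentiable. The \emph{singular set} is the relatively closed set
\[
\Sigma:=\{x\in\Omega\mid\partial u(x)\cap\partial\Omega^*\ne\emptyset\}.
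\]
\end{defin}

The name is justified by the following result.

\begin{thm}[Partial regularity \cite{FK}]\label{thm: FK}
Let $f$ and $g$ be bounded away from zero and infinity on $\Omega$ and $\Omega^*$. Near each $x\in\Omega$ for which $\partial u(x)$ meets $\Omega^*$, the function $u$ is strictly convex and has H\"older continuous gradient. It is smooth there if $f$ and $g$ are smooth.
\end{thm}

For $x\in\Omega$ the set $\partial u(x)$ is connected and meets $(\Omega^*)^{\cl}$. So Theorem \ref{thm: FK} applies at every point of $\Omega\setminus\Sigma$. In particular $\Sigma$ contains $\tear^{\cl}\cap\Omega$, and for smooth densities it is the singular set studied in \cite{CLLLWb}.

\begin{defin}[Piecewise regular targets]
We call $\partial\Omega^*$ \emph{piecewise $C^{d,\alpha}$} if it is covered by finitely many graphs $\{y_n=\psi(y_1,\dots,y_{n-1})\}$ with $[\psi]_s<\infty$, each in its own orthonormal coordinates.
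\end{defin}

This class contains bounded $C^{d,\alpha}$ domains, polyhedra, and their finite unions and intersections.

\begin{thm}[Volume near the singular set]\label{thm: OT}
Suppose that $f\ge\lambda>0$ on $\Omega$, that $g\le1/\lambda$, and that $\partial\Omega^*$ is piecewise $C^{d,\alpha}$. Then for each compact $K\subset\Omega$,
\[
|\Nb_r(\Sigma\cap K)|\le Cr^{s/(s+1)}\qquad(0<r\le1),
\]
where $C$ depends only on $n$, $s$, $\lambda$, $\Omega$, $\Omega^*$ and $K$. If $|\Nb_r(\partial\Omega)|=O(r)$ as $r\to0$, for instance if $\Omega$ is Lipschitz, the same estimate holds with $K=\Omega$.
\end{thm}

\begin{proof}
After dilating, we may assume that $\Omega$ and $\Omega^*$ lie in $B_1$ and that $u$ is $1$-Lipschitz. Fix one of the graphs covering $\partial\Omega^*$, and choose $c>0$ so that $P=c(y_n-\psi)$ is normalized. Let $Z$ be the set of $x\in K$ for which $\partial u(x)$ meets this graph. Since $Du$ pushes $f$ forward to $g$,
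\[
|\{x\in\Omega\mid|P(Du(x))|\le\delta\}|\le\lambda^{-1}\int_{\{|P|\le\delta\}}g\le C\delta.
\]
In both cases of the theorem, $|\Nb_r(K)\setminus\Omega|\le Cr$ for $r\le1$. Hence \eqref{eq: hyp} holds and Theorem \ref{thm: core} applies. Finitely many such sets $Z$ cover $\Sigma\cap K$.
\end{proof}

\begin{cor}[Dimension of the singular set]
Under the hypotheses of Theorem \ref{thm: OT}, compact subsets of $\Sigma$ have upper Minkowski dimension at most $n-1+\frac1{s+1}$. The same number bounds the packing and Hausdorff dimensions of $\Sigma$. If $\partial\Omega^*$ is piecewise $C^\infty$, all these dimensions are at most $n-1$.
\end{cor}

\begin{proof}
We have $n-\sigma=n-1+\frac1{s+1}$. Exhaust $\Omega$ by compact sets, and in the smooth case let $s\to\infty$.
\end{proof}

\section{Failure of the codimension one bound for targets of finite smoothness}\label{sec: examples}

This section proves the following theorem.

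\begin{thm}[Large tears]\label{thm: examples}
Let $s=d+\alpha\ge1$ and $\eps>0$. There are two transport problems in $\R^2$ with the following properties. In each, $\Omega$ is a disc and $f$ is constant. The target $\Omega^*$ is bounded and connected with $C^{d,\alpha}$ boundary, and $g\in C^\infty(\Omega^*)$ is bounded away from zero and infinity. The tear $\tear$ has compact closure in $\Omega$. Moreover:
\begin{enumerate}[(a)]
\item in the first problem, $\mathcal H^1(\tear)=\infty$ and $|\Nb_r(\tear)|\ge r^{\sigma+\eps}$ along a sequence $r\to0$;
\item in the second, $\tear^{\cl}$ has Hausdorff dimension at least $1+\frac1{4s}-\eps$.
\end{enumerate}
\end{thm}

\begin{rmk}[Higher dimensions]
Multiply both domains by $(0,1)^{n-2}$ and add $\frac12(x_3^2+\dots+x_n^2)$ to the potential. The source is then convex, the target is piecewise $C^{d,\alpha}$, and the tear is $\tear\times(0,1)^{n-2}$. So the exponent in Theorem \ref{thm: OT} is optimal in every dimension, and the Hausdorff dimension of $\Sigma$ can be at least $n-1+\frac1{4s}-\eps$.
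\end{rmk}

The idea is to build a potential on the target whose sections are very thin horizontal boxes. Seen in such a box, a $C^{d,\alpha}$ bump looks like a vertical needle of negligible area. A hole bounded by many such bumps therefore barely disturbs the potential, yet each needle must be jumped by the optimal map.

We use these standard facts about convex functions in the plane, all found in \cite[Chapters 2--4]{Fi17}.
\begin{enumerate}[(M1)]
\item Monge--Amp\`ere measures converge weakly under locally uniform convergence, and $\MA(v+w)\ge\MA v+\MA w$.
\item If $\MA v\ge\MA w$ on a bounded open set $O$, and $v,w$ are continuous on $O^{\cl}$, then $v-w$ attains its maximum over $O^{\cl}$ on $\partial O$.
\item On a convex body $R$, the problem $\MA w=m$, $w|_{\partial R}=0$ has a unique convex solution for every finite measure $m$, and $\sup w^2\le C|R|\,m(R)$. Solutions with $m(R)$ bounded are equicontinuous.
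\item If $\MA v$ lies between two positive constants on an open set, then $v$ is strictly convex there, with locally H\"older gradient. If this density is locally H\"older, then so is $D^2v$.
\end{enumerate}

Fix $q\ge2$ and $0<a\le10^{-3}$. From now on constants may depend on $a$, $q$ and $s$. Put
\[
L=\diag(a,a^q),\qquad L_*=\diag(a^q,a),\qquad h=a^{q+1},
\]
so that $LL_*=hI$.

\begin{defin}[Words and boxes]
Let $\mathcal D=20a\Z\cap[-\frac14,\frac14]$. For a finite or infinite word $\bp=(p_1,p_2,\dots)$ with letters in $\mathcal D^2$, set
\[
y_\bp=\sum_jL^{j-1}p_j,\qquad x_\bp=\sum_jL_*^{j-1}p_j.
\]
A word of finite length $k\ge0$ has the \emph{box} $R_\bp=y_\bp+L^k[-1,1]^2$. Fix a nonempty set $\mathcal A$ of infinite words, closed in the product topology, and let $\mathcal C=\{y_\bp\mid\bp\in\mathcal A\}$. A finite word is \emph{admissible} if it begins some word of $\mathcal A$.
\end{defin}

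Given constants $c_\bp$, we rescale a function $v$ on $R_\bp$ by
\[
v_\bp(Y):=h^{-k}\big[v(y_\bp+L^kY)-x_\bp\cdot L^kY-c_\bp\big],
\]
with $c_\bp=0$ for the empty word. This preserves Monge--Amp\`ere densities, and
\begin{equation}\label{eq: rescale}
X\in\partial v_\bp(Y)\iff x_\bp+L_*^kX\in\partial v(y_\bp+L^kY).
\end{equation}

\begin{lem}[A potential with thin sections]\label{lem: base}
There are constants $c_\bp$ and $\lambda_0,\Lambda_0>0$, and a convex function $v^0$ on $\R^2$ which is smooth off $\mathcal C$, such that $\lambda_0\le\MA v^0\le\Lambda_0$. For every admissible $\bp$, the function $v^0_\bp-|Y|^2/2$ on $[-1,1]^2$ takes values in $[0,20a^2]$ and is supported in $[-\frac12,\frac12]^2$. For the empty word this holds on all of $\R^2$.
\end{lem}

\begin{proof}
Let $b=a^{q-1}$. Choose a smooth $\vartheta$ on $\R$ with $\vartheta''>0$, $|\vartheta'|\le2$, and $\vartheta(t)=t^2/2$ on $[-1,1]$. The function
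\[
\Phi_0(y)=5+b\vartheta(y_1)+b\vartheta(y_2/b)
\]
has positive definite Hessian and satisfies $5\le\Phi_0\le5+3|y|$. Choose a smooth convex $\chi_0$ with $\chi_0(t)=|t|$ for $|t|\ge1$, and form the regularized maximum
\[
\Phi=\tfrac12\big[\Phi_0+\tfrac12|y|^2+\chi_0(\Phi_0-\tfrac12|y|^2)\big].
\]
It is smooth with positive definite Hessian. It equals $5+\frac12(by_1^2+y_2^2/b)$ on $[-1,1]\times[-b,b]$, and equals $|y|^2/2$ for $|y|\ge8$. The difference $\Psi=\Phi-|y|^2/2$ lies between $0$ and $10$. Let $\lambda_0$ and $\Lambda_0$ be the minimum and maximum of $\det D^2\Phi$.

The discs $\bar B_{8a}(p)$, $p\in\mathcal D^2$, are disjoint and lie in $[-\frac12,\frac12]^2$. If $y=p+LY$ with $Y\in[-1,1]^2$, then
\begin{equation}\label{eq: onestep}
\tfrac12|y|^2+a^2\Psi\big((y-p)/a\big)=\tfrac h2|Y|^2+p\cdot LY+\text{constant}.
\end{equation}
Define
\[
v^0(y)=\tfrac12|y|^2+\sum_{k\ge1}\ \sum_{\substack{\bp\text{ admissible}\\ \text{of length }k}}h^{k-1}a^2\,\Psi\big(a^{-1}L^{1-k}(y-y_\bp)\big).
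\]
By \eqref{eq: onestep} and induction, the $k$th partial sum rescales to $|Y|^2/2$ on each admissible box of length $k$, for a suitable $c_\bp$. In these coordinates the next generation inserts disjoint scaled copies of $\Phi$. So every partial sum is smooth and convex, with Hessian determinant in $[\lambda_0,\Lambda_0]$. The later generations add at most $10a^2/(1-h)\le20a^2$. The series converges uniformly and is locally finite off $\mathcal C$, and (M1) completes the proof.
\end{proof}

\begin{prop}[Prescribing a thin hole]\label{prop: hole}
There is $\eps_0=\eps_0(a,q)>0$ with the following property. Let $H\subset B_5$ be the closure of a Jordan domain such that $\mathcal C\subset H$ and
\begin{equation}\label{eq: thin}
|H|\le\eps_0,\qquad|H\cap R_\bp|\le\eps_0|R_\bp|\quad\text{for all admissible }\bp.
\end{equation}
Then there is a convex $u$ whose gradient pushes Lebesgue measure on $\Omega=B_7$ forward to a density $g$ on the region $\Omega^*$ between $\partial H$ and a smooth Jordan curve surrounding $H$. This density is smooth in $\Omega^*$ and satisfies $\lambda_0\le g\le4\Lambda_0$. In addition:
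\begin{enumerate}[(i)]
\item $\tear\subset B_6$, and $\tear$ contains each $x\in\Omega$ for which $\partial u(x)$ meets $H^{\inter}$;
\item $x_\bp\in\tear^{\cl}$ for every $\bp\in\mathcal A$;
\item $\partial u(x_\bp+L_*^kX)\subset y_\bp+L^kB_{0.03}(X)$ for admissible $\bp$ of length $k$ and $X\in[-0.9,0.9]^2$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a penalized equation.}
Choose a positive $\rho\in C^\infty(\R^2\setminus\mathcal C)$ with $\rho\le\eps_0\dist(\cdot,\mathcal C)^{q+1}$. Choose a smooth $F:\R\to[\lambda_0,4\Lambda_0]$ equal to $\lambda_0$ on $(-\infty,0]$ and to $4\Lambda_0$ on $[1,\infty)$. We seek a convex $v\in C(\bar B_{10})$ with
\begin{equation}\label{eq: penal}
\MA v=1_{B_{10}\setminus H}\,F\Big(\frac{v-v^0}\rho\Big),\qquad v=v^0\ \text{ on }\partial B_{10}.
\end{equation}
The boundary value is constant. Replace $v$ on the right of the equation by an arbitrary element of $C(\bar B_{10})$, and solve using (M3). By (M1), (M3) and dominated convergence, this defines a continuous map of $C(\bar B_{10})$ into itself with relatively compact range. Schauder's fixed point theorem gives a solution of \eqref{eq: penal}.

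By (M4) and the interior Schauder estimates, $v$ is smooth and locally strictly convex in $B_{10}\setminus H$. On $\{v<v^0\}$ we have $\MA v\le\lambda_0\le\MA v^0$, so (M2) gives $v\ge v^0$.

\medskip\noindent\emph{Step 2: comparison with $v^0$.}
Let $R\subset\bar B_{10}$ be a convex body, $y\in R^{\inter}$ and $\xi\in\partial v^0(y)$. Put $\beta(z)=v^0(z)-v^0(y)-\xi\cdot(z-y)\ge0$. We claim that
\begin{equation}\label{eq: barrier}
v-v^0\le\beta\text{ on }\partial R\quad\Longrightarrow\quad(v-v^0)(y)\le\sup_R\rho+C\big(|R|\,|H\cap R|\big)^{1/2}.
\end{equation}
To see this, solve $\MA w=4\Lambda_01_H$ in $R$ with zero boundary values, so that $w\le0$. On the open set $O=\{z\in R^{\inter}\mid(v-v^0)(z)>\sup_R\rho\}$ we have
\[
\MA(v+w)\ge4\Lambda_0\ge4\MA v^0=\MA(v^0+\beta).
\]
On $\partial O$ we have $v+w-v^0-\beta\le\sup_R\rho$. By (M2) the same holds in $O$. Since $\beta(y)=0$, the bound on $w$ in (M3) proves \eqref{eq: barrier}.

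Let $\delta=\frac12\cdot10^{-4}$. Taking $R=\bar B_{10}$ shows that $v-v^0\le\delta$ if $\eps_0$ is small. We show by induction on $k$ that
\begin{equation}\label{eq: close}
0\le v-v^0\le\delta h^k\quad\text{on every admissible box of length }k.
\end{equation}
Assume this for $R=R_\bp$, and let $y$ lie in the concentric box of half the size. In rescaled coordinates, a segment from $y$ to $\partial R$ ends with a piece of length $\frac12$ on which $v^0_\bp=|Y|^2/2$. Hence $\beta\ge h^k/8\ge v-v^0$ on $\partial R$. Now \eqref{eq: barrier} and \eqref{eq: thin} give
\[
(v-v^0)(y)\le\eps_0(3a^k)^{q+1}+C\sqrt{\eps_0}\,h^k\le\delta h^{k+1},
\]
provided $\eps_0$ is small in terms of $a$ and $q$. The half box contains all boxes of the next generation inside $R$, so \eqref{eq: close} follows.

\medskip\noindent\emph{Step 3: the transport problem.}
By Step 2 and Lemma \ref{lem: base}, $v$ is within $10^{-4}$ of $|y|^2/2$ on $\bar B_{10}$. Likewise each admissible $v_\bp$ is within $10^{-4}$ of $|Y|^2/2$ on $[-1,1]^2$.

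If a convex function is within $10^{-4}$ of $|\cdot|^2/2$ on $\bar B_{0.03}(Y)$, then both it and its Legendre transform have their subdifferential at $Y$ inside $B_{0.03}(Y)$. For the function this follows by testing the subgradient inequality on $\partial B_{0.03}(Y)$. For the transform, note that after subtracting $y\mapsto Y\cdot y$ the function is larger on that circle than at its center.

Let $u=v^*$. The preceding observation and \eqref{eq: rescale} give (iii). They also show that $\partial v(y)\subset B_{0.03}(y)$ and $\partial u(x)\subset B_{0.03}(x)$ for $|x|,|y|\le9$. Set
\[
\Omega^*=\{y\in B_9\setminus H\mid|Dv(y)|<7\},\qquad g=F\big((v-v^0)/\rho\big).
\]
On $\{6<|y|<8\}$ the map $Dv$ is a diffeomorphism onto its image. So $\Omega^*$ is bounded by $\partial H$ and the smooth Jordan curve $Du(\partial B_7)$. Since $|\partial v(H)|=0$, we have $Du(x)\in\Omega^*$ for almost every $x\in\Omega$. For Borel $E\subset\Omega^*$,
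\[
|\{x\in\Omega\mid Du(x)\in E\}|=|\partial v(E)|=\int_Eg.
\]

If $x\in\tear$, then $v$ is affine on the nontrivial convex set $\partial u(x)$. This set must lie in $H$, so $x\in B_6$. If instead $u$ is differentiable at $x\in\Omega$, then $Du(x)\in(\Omega^*)^{\cl}$, which is disjoint from $H^{\inter}$. This proves (i).

Finally let $\bp\in\mathcal A$. Applying the observation above in each box along $\bp$ shows that $\partial v(y_\bp)=\{x_\bp\}$. Choose $y_j\in H^{\inter}$ converging to $y_\bp$, and $x_j\in\partial v(y_j)$. Then $x_j\in\tear$ by (i), and $x_j\to x_\bp$. This proves (ii).
\end{proof}

After dividing both densities by $|\Omega|$, the map $Du$ solves \eqref{OT}. It remains to choose $\mathcal A$ and $H$.

Both holes have the same form. Fix $\chi:[-1,1]\to[0,1]$ which is smooth and positive on $(-1,1)$, equal to $1$ on $[-\frac12,\frac12]$, and equal to $\sqrt{1-t^2}$ near $t=\pm1$. Suppose $\psi$ and $\phi$ are locally $C^{d,\alpha}$ on $\R$ and smooth near $\pm1$. Suppose also that $|\psi|\le\frac12$, that $\phi\ge0$ with $\phi>0$ almost everywhere, and that $\psi(y_1)=y_2$ and $\phi(y_1)=0$ for $y\in\mathcal C$. For large $N$ put
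\begin{equation}\label{eq: H}
H=\big\{y\ \big|\ |y_1|\le1,\ \ |y_2+2|\le\chi(y_1)\,(2+\psi(y_1))\,e^{-N\phi(y_1)}\big\}.
\end{equation}
This is the closure of a Jordan domain with $C^{d,\alpha}$ boundary, and $\mathcal C\subset H\subset B_5$. Moreover $|H|\to0$ as $N\to\infty$. Taking logarithms in \eqref{eq: H} gives
\begin{equation}\label{eq: needle}
N\phi(y_1)\le\psi(y_1)-y_2\qquad\text{for }y\in H\cap[-1,1]^2.
\end{equation}

To check the regularity of $\phi$ we use an elementary criterion. Let $\varrho\ge0$ be locally Lipschitz. Suppose $\phi$ vanishes on $\{\varrho=0\}$ and is smooth elsewhere, with
\begin{equation}\label{eq: criterion}
|\phi^{(j)}|\le C\varrho^{s-j}\qquad(0\le j\le d+1)
\end{equation}
on bounded sets. Then $\phi$ is locally $C^{d,\alpha}$. Indeed, the derivatives up to order $d$ extend by zero. To compare $\phi^{(d)}$ at $t$ and $t'$, use the case $j=d+1$ when $|t-t'|$ is small compared with $\varrho(t)$, and the case $j=d$ otherwise.

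\begin{proof}[Proof of Theorem \ref{thm: examples}(a)]
Take $a=10^{-3}$ and $q>2s$. Let $\mathcal A$ consist of the word whose letters are all $0$, so that $\mathcal C=\{0\}$. With $\omega=q/s-1>1$, put
\[
\psi=0,\qquad\phi(t)=|t|^q\sin^2\big(\pi|t|^{-\omega}\big).
\]
Then \eqref{eq: criterion} holds with $\varrho=|t|^{q/s}$.

Let $M_k=a^{-k\omega}$. If $L^kY\in H$ and $Y\in[-1,1]^2$, then \eqref{eq: needle} gives
\[
N|Y_1|^q\sin^2\big(\pi M_k|Y_1|^{-\omega}\big)\le1.
\]
So either $|Y_1|\le N^{-1/(2q)}$, or $M_k|Y_1|^{-\omega}$ is within $N^{-1/4}$ of an integer. The map $Y_1\mapsto M_kY_1^{-\omega}$ sends Lebesgue measure on $(0,1]$ to a decreasing probability density on $[M_k,\infty)$ bounded by $1$. The second alternative therefore has measure at most $CN^{-1/4}$, uniformly in $k$. Thus \eqref{eq: thin} holds for large $N$, and Proposition \ref{prop: hole} provides $u$.

For large $k$, consider $U(X)=h^{-k}u(L_*^kX)$ on the square $S=(\frac14,\frac34)\times(-\frac34,-\frac14)$. By (iii),
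\[
\partial U(S)\subset(\tfrac15,\tfrac45)\times(-\tfrac45,-\tfrac15).
\]
Every subinterval of $(\frac15,\frac45)$ of length $C_1/M_k$ contains a point $Y_1$ with $\phi(a^kY_1)=0$, for some $C_1$ independent of $k$. The segment $\{a^kY_1\}\times(-4,0)$ then lies in $H^{\inter}$. If $U$ is differentiable at every point of a horizontal segment in $S$, its gradient is continuous along that segment. By (i), $\partial_1U$ then varies along it by at most $C_1/M_k$.

Since $g\le4\Lambda_0$, we have $\MA U\ge1/(4\Lambda_0)$. So the pointwise second derivatives satisfy $U_{11}U_{22}\ge1/(4\Lambda_0)$ almost everywhere. Integrating along vertical lines gives $\int_SU_{22}\le1$. Put
\[
l=65\Lambda_0C_1/M_k,\qquad J_X=X+[0,l]e_1,
\]
where $X$ ranges over the left half of $S$, which has area $\frac18$. By Fubini's theorem and Chebyshev's inequality, $\int_{J_X}U_{22}\le16\,l$ on a set of $X$ of area at least $\frac1{16}$. For almost every such $X$, the Cauchy--Schwarz inequality gives
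\[
\int_{J_X}U_{11}\ge\frac{l^2}{4\Lambda_0\cdot16\,l}>\frac{C_1}{M_k}.
\]
Hence $J_X$ contains a point at which $U$ is not differentiable.

In the original coordinates we have found a set of area at least $a^{k(q+1)}/16$, each point of which is within horizontal distance $a^{qk}l$ of $\tear$. With $r_k=2a^{qk}l=Ca^{k(q-1+q/s)}$, this yields
\[
|\Nb_{r_k}(\tear)|\ge c\,r_k^{(q+1)/(q-1+q/s)}.
\]
The exponent tends to $\sigma$ as $q\to\infty$, so we fix $q$ to make it smaller than $\sigma+\eps$. Projecting onto the $x_2$-axis also gives
\[
\mathcal H^1(\tear)\ge\int\#\big(\tear\cap\{x_2=t\}\big)\,dt\ge\frac{a^k}{16\,l}=c\,a^{k(2-q/s)}.
\]
This tends to infinity with $k$, because $q>2s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: examples}(b)]
Take $q=2s$, and write letters as $p_j=(\xi_j,\eta_j)$. Let $\mathcal A$ consist of the words with
\[
\xi_{2j}=\eta_j\qquad\text{for all }j\ge1.
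\]
If two sequences in $\mathcal D$ first differ in place $j$, and $t\in\{a,a^q\}$, then
\begin{equation}\label{eq: digits}
19a\,t^{j-1}\le\Big|\sum_it^{i-1}(\xi_i-\xi_i')\Big|\le t^{j-1}.
\end{equation}

\emph{The hole.} Let $y,y'\in\mathcal C$, and suppose their sequences $\eta$ first differ in place $j$. Their sequences $\xi$ then differ in place $2j$. So $|y_2-y_2'|\le a^{q(j-1)}$ and $|y_1-y_1'|\ge a^{2j}$, and hence
\[
|y_2-y_2'|\le a^{-q}|y_1-y_1'|^s.
\]
Thus $\mathcal C$ is the graph of a function $\psi$ on a compact set $E\subset[-\frac12,\frac12]$. This set lies in the self-similar set $E_1=\{\sum_j a^{j-1}\xi_j\mid\xi_j\in\mathcal D\}$, which is null because $a\,\#\mathcal D<1$.

Extend $\psi$ across each bounded gap of $E$ by a rescaled copy of a fixed smooth step which is constant near its ends, and by constants on the two unbounded gaps. This is Whitney's extension of the jet $(\psi,0,\dots,0)$; see \cite[Chapter VI]{St}. The result is $C^{d,\alpha}$, is bounded by $\frac12$, and satisfies
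\[
|\psi(t)-\psi(t')|\le C|t-t'|^s\qquad(t\in\R,\ t'\in E).
\]
Let $\phi$ be the $s$th power of the regularized distance to $E$, also from \cite[Chapter VI]{St}. It is comparable to $\dist(\cdot,E)^s$, and satisfies \eqref{eq: criterion} with $\varrho=\dist(\cdot,E)$.

Let $R_\bp$ be an admissible box of length $k$. It contains a point of $\mathcal C$, so \eqref{eq: needle} shows that each $y\in H\cap R_\bp$ satisfies
\[
N\phi(y_1)\le Ca^{ks}+2a^{kq}\le Ca^{ks}.
\]
Therefore $\dist(y_1,E_1)\le CN^{-1/s}a^k$. By \eqref{eq: digits}, the copies of $E_1$ of generation $k$ are at least $19a^k$ apart. So for large $N$, the rescaled coordinate $Y_1$ of $y$ is within $CN^{-1/s}$ of $E_1$. Since $E_1$ is compact and null, \eqref{eq: thin} holds for large $N$. Proposition \ref{prop: hole} now gives a transport problem in which $\tear^{\cl}$ contains all the points
\[
x_\bp=\Big(\sum_ja^{q(j-1)}\xi_j,\ \sum_ja^{j-1}\eta_j\Big),\qquad\bp\in\mathcal A.
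\]

\emph{The dimension.} Let $m=\#\mathcal D$. Choose all the $\eta_j$, and the $\xi_j$ with $j$ odd, independently and uniformly in $\mathcal D$. These choices determine a word $\bp\in\mathcal A$. Let $\pi$ be the law of $x_\bp$.

Consider a set of diameter $r=a^J<1$. By \eqref{eq: digits}, all points $x_\bp$ in this set share the digits $\eta_j$ for $j\le J$ and $\xi_j$ for $j\le J/q$. This fixes at least $J+J/(2q)-2$ of the independent digits. The set therefore has $\pi$-measure at most
\[
m^{2-J(1+1/(2q))}=m^2r^{D},\qquad D=\Big(1+\frac1{4s}\Big)\frac{\log m}{\log(1/a)}.
\]
By the mass distribution principle, $\tear^{\cl}$ has Hausdorff dimension at least $D$. Since $m\ge1/(40a)-1$, we have $D\ge1+\frac1{4s}-\eps$ when $a$ is small.
\end{proof}

\end{document}
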